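\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\Lp}{\operatorname{Lp}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Mice}{\mathfrak M}
\newcommand{\rest}{\upharpoonright}

\title{On the sharp form of the 12th Delfino problem:\\ the second Woodin cardinal}
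\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assume that every projective set is Lebesgue measurable and has the Baire
property, and that every projective relation has a projective uniformization.
We show that if $\bP^1_3$ and $\bP^1_5$ have the uniformization property, then
$M_2^\#(x)$ exists for every real $x$, so that $\bP^1_3$-determinacy holds.
Steel had obtained $M_1^\#(x)$. This is a step towards a positive answer to
the sharp form of the 12th Delfino problem, which remains open. The proof also
shows that the assumptions of the first sentence refute
$\bP^1_4$-uniformization.
\end{abstract}

\section{Introduction}

Projective determinacy has consequences of two kinds. It makes the projective
sets regular, and it supplies definable choice functions. Each kind can be had
separately at little cost. Woodin's 12th Delfino problem asked whether together
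they give $\PD$ back. Its hypothesis is the following.
\begin{itemize}
\item[$(\triangle)$] Every projective set is Lebesgue measurable and has the
Baire property, and every projective relation has a projective uniformization.
\end{itemize}
Woodin \cite{Wo} derived from $(\triangle)$ that $x^\dagger$ exists for every
real $x$. Steel answered the problem negatively: $(\triangle)$ can be forced
from infinitely many strong cardinals (see \cite{CL,HS,Sch02}). In his model,
however, uniformization does not occur at the levels which $\PD$ prescribes.
This leaves the sharp form of the problem, recently restated by Hoffelner and
M\"uller \cite{HM}.

\begin{question}\label{q:main}
Suppose that all projective sets are Lebesgue measurable and have the Baire
property, and that each $\Pi^1_{2n+1}$ has the uniformization property. Does
$\PD$ follow?
\end{question}

The best positive result known to us is due to Steel \cite[\S7]{St96}. It says
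that $(\triangle)$ and $\bP^1_3$-uniformization imply $\bD^1_2$-determinacy,
equivalently the existence of $M_1^\#(x)$ for all reals $x$. We prove the next
instance.

\begin{theorem}\label{thm:main}
Assume $(\triangle)$, and assume that $\bP^1_3$ and $\bP^1_5$ have the
uniformization property. Then $M_2^\#(x)$ exists and is $\omega_1$-iterable
for every real $x$. Hence $\bP^1_3$-determinacy holds.
\end{theorem}

The hypothesis of Question~\ref{q:main} implies that of
Theorem~\ref{thm:main}. In particular it is stronger in consistency than two
Woodin cardinals. We do not settle Question~\ref{q:main} itself, and
Section~\ref{sec:open} says where our argument stops.

The step to $M_2^\#$ differs in kind from Steel's. If $M_1^\#(r)$ does not
exist, the core model $K$ is $\Sigma^1_3$-correct, and its wellorder puts
uniformization on the wrong side of the third level. One Woodin cardinal higher,
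the same argument could only give $\bS^1_4$-uniformization, which agrees with
$\PD$. A contradiction has to be found at the fifth level. There $K$ need not be
correct, and under $(\triangle)$ it has strong cardinals, which raise the
complexity of its wellorder \cite{HS}. The following theorem reaches that level.

\begin{theorem}\label{thm:sep}
Assume $(\triangle)$ and let $n\in\{0,1\}$. Suppose that $M_n^\#(x)$ exists for
every real $x$, and that $M_{n+1}^\#(r)$ does not exist for some real $r$. Then
$\bS^1_{n+4}$ does not have the separation property.
\end{theorem}

The case $n=0$ has a byproduct. Hoffelner \cite{Ho} showed that
$\Pi$-uniformization can be forced at even levels. At the fourth level this
cannot be combined with $(\triangle)$.

\begin{corollary}\label{cor:four}
$(\triangle)$ refutes $\bS^1_4$-separation, and so it refutes
$\bP^1_4$-reduction and $\bP^1_4$-uniformization.
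\end{corollary}

The proof of Theorem~\ref{thm:sep} goes as follows. We find a single set
$\bar a$ such that every real is generic over an iterable ultrapower of
$K(\bar a)$. Such an ultrapower induces an embedding of $K$, with a fixed
critical point $\delta$. Given two of these ultrapowers, we compare their core
models. The side which sends $\delta$ further can reproduce the
$\Sigma^1_{n+4}$ facts seen by the other side. This takes the place of a
prewellordering.

Two obstacles arise, both because a real need not be generic over $K$. First,
the induced embedding of $K$ could depend on long extenders at the higher strong
cardinals of $K$, and these are too complex to use. We exclude this by following
the true cofinalities of successor cardinals through a comparison. Second, we
have to recognize an iterable ultrapower of $K(\bar a)$ from its effect on $K$
alone. For this we work in a universe whose $\omega_1$ is a successor cardinal
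of $K$. The idea of certifying a real by an iteration of a core model comes from
the proofs of $\Sigma^1_3$-correctness by Steel \cite{St96} and Schindler
\cite{SchS}.

Sections~\ref{sec:prelim} and~\ref{sec:cof} collect the tools.
Section~\ref{sec:lifts} defines $\bar a$, and Section~\ref{sec:abs} removes the
first obstacle. Section~\ref{sec:corr} proves the correctness of $K$ which we
need. Section~\ref{sec:proof} removes the second obstacle and finishes the proof.

\section{The ambient model and its core models}\label{sec:prelim}

Until the end of the proof we assume the hypotheses of Theorem~\ref{thm:sep}.
We allow $r$ to be any bounded subset of $\omega_1$. Note that $r$ may be
replaced by any such set which codes it.

\subsection{A model of projective absoluteness}

The first lemma is due to Woodin \cite{Wo}.

\begin{lemma}\label{lem:ambient}
For every $m$ there is a transitive model $N$ of $\ZFC$, with an inaccessible
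cardinal and with a real coding $r$, such that for every ordinal $\alpha\in N$
and comeager many $g\in\alpha^\omega$ the model $N[g]$ is $\Sigma^1_m$-correct.
\end{lemma}

\begin{proof}
By uniformization there is a total projective function $F$ such that transitive
models closed under $F$ are $\Sigma^1_m$-correct. Let $A$ consist of a code for
$r$ and of all $(\alpha,p,\tau,k,l)$ such that $\alpha<\omega_1$,
$p\in\Col(\omega,\alpha)$, $\tau$ is a nice name for a real, and
$F(\tau^g)(k)=l$ for comeager many $g\supseteq p$. The construction of
$N=L_{\omega_1}[A]$ is projective in the codes. Measurability excludes a
projective $\omega_1$-sequence of distinct reals \cite{Ra}. So $\omega_1$ is
inaccessible in $L[A]$, and $N\models\ZFC$. By the Baire property, $N[g]$ is
closed under $F$ for comeager many $g$.

Now repeat the construction for a much larger $m$, keeping $A$ as a predicate.
The resulting $N'\supseteq N$ sees that each countable ordinal has countably
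many subsets in $N$. Hence $\omega_1^{N'}$ is inaccessible in $N$.
\end{proof}

Fix such an $N$ for $m=100$, with an inaccessible $\Omega$. From now on $V$
denotes $V_\Omega^N$, and classes are subsets of $V$ in $N$. A \emph{collapse} is
a generic extension by some $\Col(\omega,\alpha)$ with $\alpha<\Omega$. The
following hold in $V$ and in all its collapses.
\begin{itemize}
\item[(A1)] $\Sigma^1_{100}$ statements are absolute to further collapses.
\item[(A2)] $M_n^\#(a)$ exists for every set $a$, and $M_{n+1}^\#(r)$ does not.
\item[(A3)] For each countable set $a$, only countably many sound $a$-mice
project to $a$.
\end{itemize}
It suffices to refute $\bS^1_{n+4}$-separation in some collapse of $V$.

\subsection{Core models}

We use the fine structure of \cite{St10}. Premice are built over $r$ unless
another base is named. Every base $a$ is a set of ordinals which codes $r$. A
mouse is an iterable premouse, and a weasel is a mouse of height $\Omega$. By
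$M|\alpha$ we mean the passive initial segment of height $\alpha$. An
\emph{iteration map} is the map along a branch which does not drop.

Let $\Mice(a)$ be the set of (codes for) countable $a$-mice which satisfy
$\ZFC^-$, have a largest cardinal and have no Woodin cardinal. Write $Q\le^*P$
if $Q$ embeds elementarily into an initial segment of an iterate of $P$. This
prewellorders $\Mice(a)$, and countable subsets are bounded.

By (A2) the core model $K(a)$ exists for every $a$. Put $K=K(r)$. If
$\sup a=\eta$, put $\Lp(a)=K(a)|\eta^{+K(a)}$. This is the stack of the sound
$a$-mice which project to $\eta$. We use the following standard facts. See
\cite{St96,MSS,MSch,SS} for the theory, \cite{JS} for the removal of the
measurable cardinal, and \cite{St95,Sc10,MSW} for its form above $M_n^\#$.

\begin{fact}\label{fact:K}
The following hold in $V$ and in its collapses.
\begin{enumerate}
\item Countable iterability of a premouse or phalanx implies iterability. The
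strategy picks the unique branch with an iterable $\mathcal Q$-structure, and
this $\mathcal Q$-structure is an initial segment of $M_n(\mathcal M(\T))$. So
copies and pullbacks of trees by the strategy are by the strategy. The set
$\Mice(a)$ is $\Pi^1_{n+2}$, uniformly in a code for $a$.
\item Let $M\models\ZFC$ be transitive and closed under $M_n^\#$. Its generic
extensions are $\Sigma^1_{n+2}$-correct, and $\Sigma^1_{n+3}$ statements are
absolute between them. If $V_\lambda\in M$ and $\lambda$ is a strong limit, then
$K^M|\lambda=K|\lambda$. Forcing does not change $K(a)$.
\item (Weak covering.) If $\tau>|{\sup a}|^+$ is a successor cardinal of $K(a)$,
then $\cf(\tau)\ge|\tau|$. If $\mu>\sup a$ is singular or weakly compact, then
$\mu^{+K(a)}=\mu^+$.
\item $K(a)$ is universal, and so is each weasel into which it embeds. A universal
$a$-weasel $M$ is closed under $M_n^\#$ and has the same subsets of $\sup a$ as
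$\Lp(a)$. The core models of $M$ and of its generic extensions are universal.
Two universal weasels have a common iterate, with no drop on either main branch.
\item (Definability.) $K$ has exactly one elementary embedding into each
universal weasel.
\item If an $a$-mouse of height $\omega_1$ satisfies $\ZFC^-$ and has a largest
cardinal, then its levels are $\le^*$-cofinal in $\Mice(a)$.
\end{enumerate}
\end{fact}

We also use the familiar consequence of the initial segment condition that two
extenders used at different places in a comparison are never compatible.

\section{Cofinalities in iteration trees}\label{sec:cof}

In this section $\kappa$ is a singular cardinal of uncountable cofinality with
$V_\kappa\prec V$. Fix a club $C\subseteq\kappa$ of order type $\cf(\kappa)$
which consists of singular strong limit cardinals above $\cf(\kappa)$.
Cofinalities are computed in $V$ unless we say otherwise.

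\begin{lemma}\label{lem:cof}
\begin{enumerate}
\item Let the premouse $M$ be $k$-sound, and suppose that it is the
$r\Sigma_{k+1}$-hull of $\nu$ and a finite set. Then the successor cardinals of
$M$ above $\nu$ have only finitely many different cofinalities.
\item Let $M\models\ZFC$, and let $i:M\to M'$ be an iteration map whose
generators lie below $\nu$. Let $\tau>\nu$ be regular in $M'$, and assume that
$\tau$ is a successor cardinal of $M'$ or is not in the range of $i$. Let
$\bar\tau$ be the least successor cardinal of $M$ with $i(\bar\tau)\ge\tau$.
Then $\cf(\tau)=\cf(\bar\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\tau>\nu$ be a successor cardinal which is not a projectum. Let
$l\le k$ be largest with $\tau<\rho_l(M)$. The $l$-th reduct of $M$ is the
$\Sigma_1$-hull of a finite set and an ordinal below $\tau$. The corresponding
hulls of the proper initial segments of this reduct belong to $M$, so they are
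bounded in $\tau$, and their suprema converge to $\tau$. Thus
$\cf(\tau)=\cf(\rho_l(M))$.

(2) Iteration maps are continuous at successor cardinals, so we may assume that
$\tau$ is not in the range. Let $\zeta$ be least with $i(\zeta)>\tau$. Then
$\bar\tau=\zeta^{+M}$. The ordinal $\sup i[\zeta]$ is at most $\nu$ or is
singular in $M'$, so it is below $\tau$. For $\gamma<\bar\tau$, the ordinals
$i(f)(b)$ with $f\in M|\gamma$ and $b\in\nu^{<\omega}$ lie in a set of $M'$ of
size at most $\max(\nu,\sup i[\zeta])$. So those below $\tau$ are bounded in
$\tau$. As $\gamma\to\bar\tau$ they exhaust $\tau$.
\end{proof}

\begin{definition}
Let $M$ be a premouse and $\xi\le o(M)$.
\begin{enumerate}
\item $\xi$ is \emph{rich} in $M$ if for every $\xi'<\xi$, unboundedly many
cardinals below $\kappa$ occur as the cofinality of a successor cardinal of
$M|\xi$ above $\xi'$.
\item $\xi$ is \emph{marked} in $M$ if there is a continuous increasing sequence
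$\langle\xi_\theta:\theta\in C\rangle$ of limit cardinals of $M|\xi$, cofinal in
$\xi$, such that $\cf(\xi_\theta^{+M|\xi})=\theta^+$ for stationarily many
$\theta$.
\end{enumerate}
\end{definition}

Both notions depend only on $M|\xi$, and marked ordinals are rich. By weak
covering, $\kappa$ is marked in $K$. The next lemma says that an iteration can
move this pattern of cofinalities but cannot create it.

\begin{lemma}\label{lem:origin}
Let $\U$ be a normal tree on a premouse $M\models\ZFC$, with models $M_\gamma$
and extenders $E_\gamma$.
\begin{enumerate}
\item If $\zeta$ is a marked cardinal of $M$ and $[0,\beta]_U$ does not drop,
then $\sup i_{0,\beta}[\zeta]$ is marked in $M_\beta$.
\item Let $\xi$ be marked in $M_\beta$, with $\lh(E_\gamma)<\xi$ for all
$\gamma<\beta$. Then $[0,\beta]_U$ does not drop, and
$\xi=\sup i_{0,\beta}[\zeta]$ for some $\zeta$ which is rich in $M$ and is a
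limit of cardinals of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\langle\zeta_\theta\rangle$ witness that $\zeta$ is marked, and put
$\xi_\theta=\sup i_{0,\beta}[\zeta_\theta]$. Let $\gamma$ be the first node on
the branch such that $i_{\gamma,\beta}$ is the identity below
$\sup i_{0,\gamma}[\zeta_\theta]$. This supremum is $\xi_\theta$, it bounds the
generators of $M_\gamma$, and it has the same successor in $M_\gamma$ and
$M_\beta$. By Lemma~\ref{lem:cof}(2) that successor has the cofinality of
$\zeta_\theta^{+M}$.

(2) We first find $\gamma\le_U\beta$, with no drop in $(\gamma,\beta]_U$, and a
rich $\zeta_1$ of $M_\gamma$ above its generators, such that
$\sup i_{\gamma,\beta}[\zeta_1]=\xi$. If the lengths of the extenders are bounded
in $\xi$, take $\gamma=\beta$ and $\zeta_1=\xi$.

Otherwise $\cf(\beta)=\cf(\kappa)$. For club many $\theta$ there is then a limit
$\beta_\theta<_U\beta$, beyond all drops of the branch, with
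$\delta(\U\rest\beta_\theta)=\xi_\theta$. The successor $\xi_\theta^+$ is the
same in $M_{\beta_\theta}$ and $M_\beta$. If it has cofinality $\theta^+$, then,
as $\cf(\beta_\theta)<\theta$, there are $\gamma_\theta<_U\beta_\theta$ and
$\tau_\theta$ such that $i_{\gamma_\theta,\beta_\theta}$ sends $\tau_\theta$ to
$\xi_\theta^+$ and is continuous there. (The height of a model is allowed as a
value.) By Fodor's lemma we may take $\gamma_\theta=\gamma$ on a stationary set,
with $\gamma$ so large that $\xi=i_{\gamma,\beta}(\zeta_1)$ for some $\zeta_1$.
Since $i_{\gamma,\beta_\theta}(\zeta_1)\ge\xi_\theta$, we have
$\tau_\theta\le\zeta_1^{+M_\gamma}$. The $\tau_\theta$ have distinct
cofinalities $\theta^+$, so all but two of them are below $\zeta_1$. Also
$i_{\gamma,\beta}(\tau_\theta)\ge\xi_\theta$. So $\gamma$ and $\zeta_1$ are as
required.

By Lemma~\ref{lem:cof}(1), no level of $M_\gamma$ at or above $\zeta_1$ projects
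below $\zeta_1$, and $[0,\gamma]_U$ does not drop. Let $\zeta$ be least with
$i_{0,\gamma}(\zeta)\ge\zeta_1$. Apply Lemma~\ref{lem:cof}(2) to the large
successor cardinals $\tau<\zeta_1$. Those with $\bar\tau\ge\zeta$ account for at
most two cofinalities. The others show that $\zeta$ is rich and is mapped
cofinally into $\zeta_1$.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\T$ be a normal tree on $K$ with last model $M_\beta$ and no drop on
$[0,\beta]_T$. Let $\xi$ be a limit cardinal of $M_\beta$ with
$\lh(E_\gamma)<\xi$ for all $\gamma<\beta$. If
$\sigma:K|\kappa\to M_\beta|\xi$ is cofinal and $\Sigma_0$-elementary, and
$\sigma\in V$, then $\sigma=i_{0,\beta}\rest(K|\kappa)$.
\end{lemma}

\begin{proof}
Let $R=\Ult(K,\sigma)$, with ultrapower map $\sigma^+$. Let $\Phi$ be the phalanx
of $\T$ followed by $R$, with exchange ordinal $\xi$.

We check that $\Phi$ is iterable. A countable hull of $R$ consists of points
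$\sigma^+(f_m)(b_m)$, $m<\omega$. As $\cf(\kappa)>\omega$, there is
$\theta<\kappa$ such that $\sigma(\theta)$ bounds all $b_m$ and all ordinals of
the hull below $\xi$. We may take the $f_m$ to have domain $\theta^{<\omega}$.
Since $V_\kappa\prec V$, there are $f'_m\in K|\kappa$ such that
$\langle f'_m\rangle$ and $\langle f_m\rangle$ have the same type in $K$ over
$K|\theta^+$. Then $\sigma^+(f_m)(b_m)\mapsto\sigma(f'_m)(b_m)$ embeds the hull
into $M_\beta|\xi$ and fixes its part below $\xi$. Hence a tree on a countable
hull of $\Phi$ copies to a normal continuation of an initial segment of $\T$.

Compare $\Phi$ with the phalanx of $\T$. All new extenders have length above
$\xi$. By universality both sides reach the same weasel $Z$ without dropping.
Suppose that the $\Phi$-side does not end above $R$. Then both main branches
start at $K$, and their maps agree by Fact~\ref{fact:K}(5). The model at which
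the branches split is generated by the range of its map from $K$ and by ordinals
which neither side moves. So the two maps from that model agree, and the next
extenders are compatible. This is impossible.

Thus there is $k:R\to Z$ which is the identity below $\xi$, and the map of the
other main branch is $k\circ\sigma^+$. This map agrees with $\sigma$ on
$K|\kappa$. So each extender on that branch has length below $\xi$ or critical
point at least $\xi$. Those of the first kind lead to a node $\gamma\le\beta$
with $i_{0,\gamma}\rest(K|\kappa)=\sigma$ and
$M_\gamma|\xi=Z|\xi=M_\beta|\xi$. The last equation gives $\gamma=\beta$.
\end{proof}

\section{The base model and its lifts}\label{sec:lifts}

For $\lambda=|V_\lambda|$ of cofinality $\omega_1$, let $a_\lambda$ be an
unbounded subset of $\lambda$ which codes $V_\lambda$. We arrange that
$a_\lambda\cap\omega$ is a fixed real coding $r$. This real can be prescribed.
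The next lemma is a lift-up argument of the kind used for the covering lemma
\cite{MSS}; compare \cite{Ha,HS}.

\begin{lemma}\label{lem:base}
There are a set $\bar a$, with supremum $\eta$, and an unbounded class $\Lambda$
with the following property. For $\lambda\in\Lambda$ there is a cofinal
elementary $\pi_\lambda:\Lp(\bar a)\to\Lp(a_\lambda)$ such that
$\Ult(K(\bar a),\pi_\lambda)$ is iterable.
\end{lemma}

\begin{proof}
By (A3) the height of $\Lp(a_\lambda)$ is below $\lambda^+$. As $\lambda$ is
singular, this height has cofinality below $\lambda$. By Fodor's lemma there is
$\mu=\mu^\omega$ which bounds this cofinality for unboundedly many $\lambda$.

For such $\lambda$, take a countably closed elementary submodel of size $\mu$ of
a large rank initial segment, cofinal in $\Lp(a_\lambda)$. Its collapse gives a
cofinal $\pi:\bar L\to\Lp(a_\lambda)$, where $\bar L$ is an initial segment of
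some $\Lp(\bar a)$. The extender derived from $\pi$ is countably complete.
Suppose $\bar L\ne\Lp(\bar a)$, and take the first level of $\Lp(\bar a)$ at or
above $\bar L$ which projects to $\sup\bar a$. Its fine ultrapower by $\pi$ is
a sound $a_\lambda$-mouse which extends $\Lp(a_\lambda)$ and projects to
$\lambda$. This is absurd, so $\bar L=\Lp(\bar a)$. Countable completeness also
makes $\Ult(K(\bar a),\pi)$ iterable. There are only set many $\bar a$, so one of
them occurs for unboundedly many $\lambda$.
\end{proof}

Fix $\bar a$ and put
\[
 W_0=K(\bar a),\qquad W=K^{W_0}.
\]
Let $i:K\to W$ be the elementary embedding.

\begin{definition}
A \emph{lift} is a cofinal elementary embedding $\pi:\Lp(\bar a)\to L_\pi$ with
$L_\pi$ transitive. Let $j_\pi:W_0\to M_\pi=\Ult(W_0,\pi)$ be the ultrapower
formed with functions on $\eta$ and seeds below $\pi(\eta)$. Put
\[
 W_\pi=j_\pi(W),\qquad e_\pi=j_\pi\circ i:K\to W_\pi .
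\]
The lift is \emph{true} if $M_\pi$ is iterable. It \emph{covers} a real $x$ if
$x\in L_\pi[h]$ for some $L_\pi$-generic $h\subseteq\Col(\omega,\pi(\eta))$.
\end{definition}

If $\pi$ is true, then $M_\pi$ is universal, because it computes the successors
of large singular strong limits of large cofinality. Shrinking $\Lambda$, we may
assume that all $e_{\pi_\lambda}$ have the same critical point $\delta\le\eta$.

Fix $\kappa>|\eta|^{++}$ of cofinality $|\eta|^{++}$ such that
$V_\kappa\prec V$, also in the language with predicates for $W_0$ and $i$. Choose
the club $C$ of Section~\ref{sec:cof} with all its members closed under $i$. For
$\theta\in C\cup\{\kappa\}$ the map $X\mapsto i(X)\cap\theta$ is injective on
$P(\theta)\cap K$, so
\[
 \theta^{+W}=\theta^{+K}=\theta^+ .
\]
Fix a level $K_0\prec K|\kappa^+$ of height below $\kappa^+$. Let
$g\subseteq\Col(\omega,\kappa)$ be generic, and let $z\in V[g]$ be a real which
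codes $K_0$, $W_0|\kappa$ and $i\rest(K|\kappa)$. Every $j_\pi$ is continuous at
$\kappa$. So $j_\pi(W|\kappa)$ and $e_\pi\rest(K|\kappa)$ can be read off from
$\pi$ and $z$.

When we work in $V[g]$, lifts are countable. A \emph{test} is a member $Q$ of
$\Mice(\bar a)$ with $Q|\eta^{+Q}=\Lp(\bar a)$.

\begin{lemma}\label{lem:true}
The following hold in $V[g]$.
\begin{enumerate}
\item A lift $\pi$ is true iff $\Ult(Q,\pi)$ is iterable for every test $Q$, iff
this holds for a $\le^*$-cofinal set of tests. So truth is $\Pi^1_{n+3}(z)$.
\item Every real is covered by a true lift.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Q\le^*R$, where $R$ is a test or $W_0$, and let $\Ult(R,\pi)$ be
iterable. Copy the witnessing tree from $R$ to $\Ult(R,\pi)$. The last copy map
agrees with $\pi$ on $\Lp(\bar a)$. So $\Ult(Q,\pi)$ embeds into a level of the
last model, and is iterable. Conversely, each countable hull of a level of
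$M_\pi$ embeds into a level of $\Ult(Q,\pi)$ for some test $Q$.

(2) A real $x$ has a name in $V_\lambda$ for some $\lambda\in\Lambda$ above
$\kappa$. In a further collapse $\pi_\lambda$ is a countable true lift which
covers $x$. Now use (A1).
\end{proof}

\section{Absorbing a lift into an iteration of $K$}\label{sec:abs}

Let $t$ be an elementary embedding of a premouse which extends
$K|\delta^{+K}$. Form $\Ult(K,t)$ with functions on $\delta^{<\omega}$ and seeds
in $t(\delta)^{<\omega}$. Let $e_t$ be the ultrapower map, and put
$Q_t=e_t(K|\kappa)=\Ult(K|\kappa,t)$.

If $\Ult(K,t)$ is iterable, then its iterations based on $Q_t$ correspond to the
iterations of $\Ult(K_0,t)$ based on $Q_t$. We call them \emph{iterations of
$Q_t$}. The only role of $K_0$ is to supply all the $\mathcal Q$-structures.

\begin{definition}
A lift $\pi$ is \emph{absorbed} by $t$ if there are an iteration map
$u:Q_t\to Q^*$ and a $\Sigma_0$-elementary $k:j_\pi(W|\kappa)\to Q^*$ such that
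\[
 k\circ e_\pi=u\circ e_t\quad\text{on }K|\kappa .
\]
\end{definition}

We shall use the following remark twice. Let $e:K\to R$ be elementary with
critical point $\delta$, and let $t:R\to R^*$ be elementary. For $f\in K$ with
domain $\delta^{<\omega}$ we have $e\circ f=e(f)\rest\delta^{<\omega}\in R$. So
\begin{equation}\label{eq:shift}
 [b,f]\mapsto t(e\circ f)(b)
\end{equation}
is an elementary embedding of $\Ult(K,t)$ into $R^*$. It is the identity below
$t(\delta)$, and its composition with $e_t$ is $t\circ e$.

\begin{theorem}\label{thm:absorb}
The cardinal $\delta$ is strong in $K$. For every $\lambda\in\Lambda$ above
$\kappa$ there is a total extender $E$ on the $K$-sequence, with critical point
$\delta$, such that $\pi_\lambda$ is absorbed by $i_E$.
\end{theorem}

\begin{proof}
Work in $V$. Write $j$, $e$, $M$, $W'$ for $j_\pi$, $e_\pi$, $M_\pi$, $W_\pi$,
where $\pi=\pi_\lambda$, and put $\kappa'=j(\kappa)=\sup e[\kappa]$. Since
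$V_\lambda\in M$, we have $W'|\lambda=K|\lambda$.

\medskip\noindent
\emph{Claim. In $W'$ the ordinal $\kappa'$ is marked, and $\kappa$ is the only
rich cardinal below $\kappa'$.}

If $\theta\in C$ has cofinality above $|\eta|$, then $j$ is continuous at
$\theta$ and at $\theta^+=\theta^{+W}$. So the ordinals $\sup j[\theta]$ witness
that $\kappa'$ is marked. No ordinal below $\kappa$ is rich. The successor
cardinals of $K$ in $(\kappa,\lambda)$ have cofinality above $\kappa$ by weak
covering, so no cardinal in $(\kappa,\lambda]$ is rich.

Now let $\tau\in(\lambda,j(\theta))$ be a successor cardinal of $W'$, where
$\theta\in C$. By weak covering in $M$, $\mu=\cf^M(\tau)\ge\lambda$. If
$\mu=\lambda$, then $\cf(\tau)=\omega_1$. If $\mu>\lambda$, then for each
$f:\eta\to\theta$ in $W_0$ the range of $j(f)$ meets $\mu$ in a bounded set.
These ranges cover $\mu$, so $\cf(\tau)=\cf(\mu)\le2^\theta<\kappa$. Hence no
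cardinal in $(\lambda,\kappa')$ is rich. This proves the claim.

\medskip
Compare $K$ with $W'$, by trees $\T$ and $\U$, and let $Z$ be the common last
model. All extenders used have length above $\lambda$. By
Lemma~\ref{lem:origin}(1), $Z$ has a marked ordinal above $\lambda$. Let $\xi$ be
the least one. Let $\beta$ and $\beta'$ be the first nodes of $\T$ and of $\U$
whose models agree with $Z$ below $\xi$.

By Lemma~\ref{lem:origin}(2) the branches to $\beta$ and $\beta'$ do not drop,
and $\xi=\sup i^\U_{0,\beta'}[\zeta]$ for a rich cardinal $\zeta$ of $W'$. If
$\zeta>\kappa'$, then $\sup i^\U_{0,\beta'}[\kappa']$ is marked and lies in
$(\lambda,\xi)$. So $\zeta\in\{\kappa,\kappa'\}$ by the claim.

Suppose $\zeta=\kappa$. By Lemma~\ref{lem:unique}, $i^\U_{0,\beta'}$ and
$i^\T_{0,\beta}$ agree on $K|\kappa$. They are not the identity there, since
$\xi>\lambda$. So the first extenders on the two branches are compatible, which
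is impossible. Thus $\zeta=\kappa'$, and Lemma~\ref{lem:unique} gives
\begin{equation}\label{eq:comm}
 i^\U_{0,\beta'}\circ e=i^\T_{0,\beta}\quad\text{on }K|\kappa .
\end{equation}
The critical point of this map is at most $\delta$. If it were smaller, the two
first extenders would again be compatible. So the first extender $G=E^\T_\alpha$
on $[0,\beta]_T$ has critical point $\delta$. Its initial segments of length
below $\lambda$ show that $\delta$ is $<\lambda$-strong in $K$, by extenders on
the sequence. As $\lambda\in\Lambda$ was arbitrary, $\delta$ is strong in $K$.

The minimality of $\xi$ and Lemma~\ref{lem:origin}(1) also give:
\begin{itemize}
\item[$(*)$] if $\alpha+1\le_T\gamma<\beta$ and $[0,\gamma]_T$ does not drop, then
$\lh(E^\T_\gamma)<\sup i^\T_{0,\gamma}[\kappa]$.
\end{itemize}

Choose a successor cardinal $\chi$ of $K$ such that $\T\rest(\beta+1)$ is based
on $K|\chi$. Choose $E$ on the $K$-sequence with critical point $\delta$ and
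strength above $\chi$, and put $K'=\Ult(K,E)$. Since $K'|\chi=K|\chi$, we can
regard $\T\rest(\alpha+2)$ as a tree on $K'$. Let
\[
 \iota:\Ult(K,G)\to\Ult(K',G)
\]
be the map \eqref{eq:shift} for $i_E$ and $i^{K'}_G$. It is the identity below
$\lh(G)$. Copy the rest of $\T\rest(\beta+1)$ onto $K'$. Use $\iota$ at the node
$\alpha+1$, and at the earlier nodes use the identity on the iterates of
$K|\chi$.

At nodes above $\alpha+1$ in the tree order, the copied extenders come from the
image of $i_E(K|\kappa)$, by $(*)$. At the other nodes they come from the image of
$K|\chi$, and $\chi<i_E(\delta)$. So the copy is an iteration of $Q_{i_E}$. If $u$
is its map and $\iota_\beta$ is the last copy map, then
$\iota_\beta\circ i^\T_{0,\beta}=u\circ i_E$. By \eqref{eq:comm}, the restriction
$k$ of $\iota_\beta\circ i^\U_{0,\beta'}$ to $W'|\kappa'$ is as required.
\end{proof}

We may apply this in any collapse, with any real $y$ coding $r$ in place of $r$.
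So each such $K(y)$ has infinitely many measurable cardinals.

\section{Correctness of universal weasels}\label{sec:corr}

We need that universal weasels are $\Sigma^1_{n+3}$-correct. For $n=0$ this is
Steel's theorem. For $n=1$, Schindler \cite{Sch06} proves such a result from a
Woodin cardinal and an additional iterability hypothesis. We have neither, so we
give a proof in our setting.

In the next three statements $n=1$, so $\bD^1_2$-determinacy holds. Let $u_k$ be
the uniform indiscernibles. Relations on $u_\omega$ are classified through sharp
codes.

\begin{fact}\label{fact:dst}
\begin{enumerate}
\item There are a complete $\Pi^1_3$ set $U$, a norm $\varphi$ on $U$, and a
$\Sigma^1_3$ relation $\preceq$ such that for $w\in U$: $v\preceq w$ iff $v\in U$
and $\varphi(v)\le\varphi(w)$ \cite{Mo}.
\item $\Pi^1_3$ is closed under the quantifier $\exists y\in M_1(x)$
\cite{KMS,St95}.
\item (Kechris--Martin \cite{KM}.) $\bS^1_3$ is closed under the quantifier
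$\forall\gamma<u_\omega$.
\item The classes of a $\bD^1_3$ prewellordering can be enumerated by a $\bD^1_3$
function on $u_\omega$. If $u_k<\gamma<u_{k+1}$, there is a $\bD^1_3$ surjection
of $u_k$ onto $\gamma$. For $2\le k<\omega$ there is a cofinal $\bD^1_3$ map from
$u_2$ to $u_k$. See \cite{KM}, \cite[\S2]{Zh1} and \cite[\S2]{Zh2}.
\item (Hjorth, see \cite[\S7]{St96}.) An inner model which is closed under sharps
and computes $u_2$ correctly is $\Sigma^1_3$-correct.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:below}
There are $\bS^1_3$ relations which, for $P\in\Mice(a)$, express that
$Q\in\Mice(a)$ and $Q\le^*P$, respectively $Q<^*P$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:K}(1), the correct branch through a tree $\T$ on $P$ lies in
$M_1(c)$, where $c$ codes $P$ and $\T$. So $\T$ follows the strategy iff at no
limit stage is there a cofinal branch in $M_1(c)$, different from the chosen one,
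with an iterable $\mathcal Q$-structure. This is $\Sigma^1_3$ by
Fact~\ref{fact:dst}(2).
\end{proof}

\begin{proposition}\label{prop:unbounded}
There is a bounded $a\subseteq\omega_1$ which codes $r$ and for which $\Mice(a)$
is not $\bS^1_3$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{lem:below} and (A1), $\le^*$ is then a $\bD^1_3$
prewellordering of $\Mice(a)$, in every collapse and for every countable $a$.

Let $\gamma^*\le u_\omega$ be least such that some $\bD^1_3$ function $f$ maps
$\gamma^*$ cofinally into the classes of $\Mice(r)$. Then $f$ is bounded on proper
initial segments. Countable sets of mice are bounded, so
$\gamma^*\in\{u_1,u_2\}$ by Fact~\ref{fact:dst}(4). Let the real $y\in V$ code $r$
and the parameters for $\Mice(r)$ and $f$. Carry out Section~\ref{sec:lifts} with
$y\in W_0$. Call a cardinal $\mu$ of a premouse $H$ \emph{$L$-Woodin} if it is
Woodin in $L[H|\mu]$.

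\medskip\noindent
\emph{Claim 1. $\gamma^*=u_2$, and $W_0$ has no $L$-Woodin cardinal.}

In $V[g]$ choose $\gamma_0<\gamma^*$ with $K_0\le^*f(\gamma_0)$. If the claim
fails, we define in $V$ an iterate $H^*$ of a countable mouse $H\models\ZFC$ which
contains $y$ and is closed under $M_1^\#$.
\begin{itemize}
\item If $\gamma^*=u_1$, let $H$ be a countable hull of $K(y)$, and iterate a
normal measure of $H$ past $\gamma_0$.
\item Otherwise let $H$ be a countable hull of $W_0$, with an $L$-Woodin cardinal
$\mu$. Use Woodin's genericity iteration for names (see \cite[\S7]{St10}) to make
every real $w\in V[g]$ generic over $L[H^*|\mu^*]$, where $\mu^*$ is the image of
$\mu$. Use only total extenders whose strength is inaccessible but not Mahlo.
Once $\mu^*$ is collapsed, $\omega_1^{+L[w]}\le\omega_1^{+L[c]}$ for every such
$w$ and every code $c$ of $H^*|\mu^*$.
\end{itemize}
In both cases, in a further collapse $V[g][G]$, the model $H^*[G]$ contains a
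code for an ordinal $\gamma_1<\gamma^*$ which bounds the ordinal now given by the
old code for $\gamma_0$. The statement that some $Q\in\Mice(r)$ is above
$f(\gamma)$ for all $\gamma\le\gamma_1$ is true. It is $\Sigma^1_3$ in $y$ and
that code by Fact~\ref{fact:dst}(3). So there is such a $Q$ in $H^*[G]$. As
$K^{H^*}$ is universal there, $K_0\le^*K^{H^*}$. Apply Lemma~\ref{lem:origin} to
the comparison of these two mice in $V$. By (1) the $K_0$-side has a marked
ordinal, so by (2) some successor cardinal of $K^{H^*}$ has uncountable
cofinality in $V$.

On the other hand, every regular cardinal of $H^*$ which is not weakly compact in
$H^*$ has cofinality $\omega$ in $V$. This follows by induction along the tree.
At successor steps use Lemma~\ref{lem:cof}(2) above the strength of the extender,
and the agreement of the models up to it. At limits use the continuity of
iteration maps at regular nonmeasurable cardinals. By weak covering in $H^*$, the
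$H^*$-cofinality of a successor cardinal of $K^{H^*}$ is never weakly compact in
$H^*$. So all these successor cardinals have cofinality $\omega$ in $V$. This
contradiction proves Claim~1.

\medskip
Work in $V[g]$. Call a test \emph{plain} if it is closed under sharps and has no
$L$-Woodin cardinal. Call a lift $\pi$ \emph{good} if $\Ult(Q,\pi)$ is wellfounded
for all plain tests $Q$. True lifts are good.

\medskip\noindent
\emph{Claim 2. The set of good lifts is $\bS^1_3$.}

Let $Q\le^*P$ with $Q$ plain. At each limit stage of their comparison,
$\delta(\T)$ is a cardinal of an iterate of $Q$. So the $\mathcal Q$-structure is
a level of $L[\mathcal M(\T)]$. The trees with such $\mathcal Q$-structures form
a $\Sigma^1_2$ set and follow the strategy. Hence ``$\Ult(Q,\pi)$ is wellfounded
for all plain $Q\le^*P$'' is $\Pi^1_2$ in $P$, $\pi$ and $z$. The lift is good iff
each class of $\Mice(\bar a)$ has a member $P$ with this property. Now apply
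Fact~\ref{fact:dst}(3) and (4).

\medskip\noindent
\emph{Claim 3. If $\pi$ is good and $h$ is generic over $L_\pi$, then $L_\pi[h]$
is $\Sigma^1_3$-correct.}

By Claim~1, $M_\pi$ is wellfounded, and so it is closed under sharps. For each
level $P\in\Mice(r)$ of $W|\kappa^+$, the $\Sigma^1_3$-correct model $W_0[g]$
contains a code for some $\gamma$ with $P\le^*f(\gamma)$. These levels are
cofinal in $\Mice(r)$, so these $\gamma$ are cofinal in $u_2$. Thus the ordinals
$\omega_1^{+L[B]}$, for $B\in P(\kappa)\cap W_0$, are cofinal in $u_2$. The map
$j_\pi$ fixes $\omega_1=\kappa^+$, so
$\omega_1^{+L[B]}\le\omega_1^{+L[j_\pi(B)]}$. Let
$G\subseteq\Col(\omega,j_\pi(\kappa))$ be generic over $V[g]$. This is Cohen
forcing, which does not change $u_2$. So $M_\pi[h][G]$ computes $u_2$ correctly,
and it is $\Sigma^1_3$-correct by Fact~\ref{fact:dst}(5). By closure under sharps,
so is $M_\pi[h]$, and this model has the same reals as $L_\pi[h]$.

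\medskip
By Claim~3 and Lemma~\ref{lem:true}(2), $x\in U$ iff there are a good $\pi$ and a
generic $h$ with $x\in L_\pi[h]\models x\in U$. By Claim~2, $U$ is $\bS^1_3$, which
is absurd.
\end{proof}

If $n=1$, we now replace $r$ by the set given by
Proposition~\ref{prop:unbounded}, and we make the choices of
Section~\ref{sec:lifts} anew. Let $c\mapsto c^*$ reduce $\Mice(r)$ to $U$,
recursively in a code for $r$. Then in every collapse:
\begin{itemize}
\item[$(\dagger)$] If $w\in U$ and $\mathcal P$ is cofinal in $\Mice(r)$, there is
$P\in\mathcal P$ such that $w\preceq c^*$ for every code $c$ of $P$.
\end{itemize}
Otherwise the codes $c$ with $c^*\preceq w$ would form a cofinal $\bS^1_3$ subset
of $\Mice(r)$, and $\Mice(r)$ would be $\bS^1_3$ by Lemma~\ref{lem:below}.

\begin{theorem}\label{thm:correct}
Let $n\in\{0,1\}$. In every collapse, every generic extension $M[h]$ of a
universal $a$-weasel $M$ is $\Sigma^1_{n+3}$-correct.
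\end{theorem}

\begin{proof}
Let $\psi(x,y)$ be a true $\Pi^1_{n+2}$ statement, where $x\in M[h]$ codes $r$.
We need such a $y$ in $M[h]$.

Let $n=0$. Steel's theorem \cite[\S7]{St96} says that $K(x)$ is
$\Sigma^1_3$-correct if there are two measurable cardinals and no inner model
over $x$ with a Woodin cardinal. Applied inside $K(x\oplus y)$, it gives a witness
in $\Lp(x)$, and $\Lp(x)\subseteq K(x)^{M[h]}$.

Let $n=1$. Let $w(x,y)\in U$ be the real to which $\psi(x,y)$ reduces. Collapse a
large singular $\theta$ with $\theta^{+K^M}=\theta^+$, by a generic $G$. By
Fact~\ref{fact:K}(6) and $(\dagger)$, some level of $K^M$ has a code
$c\in M[h][G]$ with $w(x,y)\preceq c^*\in U$. The statement
$\exists y'\,(w(x,y')\preceq c^*)$ is $\Sigma^1_3$. So $M[h][G]$ contains a
witness, and by Fact~\ref{fact:K}(2) so does $M[h]$.
\end{proof}

\section{The failure of $\bS^1_{n+4}$-separation}\label{sec:proof}

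We work in $V[g]$, where $\omega_1=\kappa^{+K}=\kappa^{+W_0}$.

\subsection{Absorbed lifts are true}

\begin{lemma}\label{lem:sound}
If $\Ult(K,t)$ is iterable and the lift $\pi$ is absorbed by $t$, then $\pi$ is
true.
\end{lemma}

\begin{proof}
Let $u$ and $k$ witness the absorption, and write $j=j_\pi$. Extend $u$ to
$\Ult(K,t)$ and compose with $e_t$. This gives a weasel $K^*$ and an elementary
$v:K\to K^*$ with $k\circ j\circ i=v$ on $K|\kappa$.

Let $P\prec K|\kappa^+$ be a proper level. Inside $K$, copy $P$ to a structure
with universe $\kappa$ which is the union of an elementary chain of structures
$P_\alpha$, where $P_\alpha$ has universe $\alpha$ and $\alpha$ runs through a
cofinal subset of $\kappa$. Put
\[
 P^\flat=\bigcup_\alpha i(P_\alpha).
\]
This is the restriction to $\kappa$ of the image of that structure under $i$. So
$P^\flat\in W$, and $P$ embeds into $P^\flat$, which embeds into $i(P)$. Hence, up
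to isomorphism, the structures $P^\flat$ form a cofinal subset of $\Mice(r)$, and
their heights are cofinal in $\kappa^+$.

Since $j$ is continuous at $\kappa$, we have
$j(P^\flat)=\bigcup_\alpha j(i(P_\alpha))$. So $k$ embeds $j(P^\flat)$ into the
copy of $v(P)$. Therefore
\begin{equation}\label{eq:flat}
 j(P^\flat)\text{ is isomorphic to a member of }\Mice(r).
\end{equation}
In particular $M'=\Ult(W_0|\kappa^+,\pi)$ is wellfounded. It is a model of
$\ZFC^-$ of height $\omega_1$. Let $G\subseteq\Col(\omega,j(\kappa))$ be generic
over $V[g]$. Then $M'[G]$ contains all countable ordinals of $V[g][G]$, so it is
$\Sigma^1_2$-correct.

Let $Q\prec W_0|\kappa^+$ be a proper level. By Fact~\ref{fact:K}(6) and
Lemma~\ref{lem:true}(1), it suffices to show that $j(Q)$ is iterable. If $n=0$,
this is a $\Pi^1_2$ statement which holds in $M'[G]$ by elementarity, and we are
done.

Let $n=1$. Let $\dot w\in W_0|\kappa^+$ be the $\Col(\omega,\kappa)$-name for the
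member of $U$ which expresses the iterability of $Q$. By $(\dagger)$ there is $P$
such that $\dot w^g\preceq(\dot c^g)^*$, where $\dot c$ names the generic code of
$P^\flat$. As $W_0[g]$ is $\Sigma^1_3$-correct, some condition $p$ forces this
over $W_0|\kappa^+$. Take $G$ with $j(p)\in G$. Then
$j(\dot w)^G\preceq(j(\dot c)^G)^*$ holds in $M'[G]$, and being $\Sigma^1_3$ it is
true. The right side belongs to $U$ by \eqref{eq:flat}. So the left side belongs
to $U$, which means that $j(Q)$ is iterable.
\end{proof}

\subsection{Comparing two witnesses}

Let $A$ be a lightface $\Sigma^1_{n+4}$ set. A lift $\pi_0$ \emph{confirms}
$x\in A$ if $x\in L_{\pi_0}[h]\models x\in A$ for some $L_{\pi_0}$-generic
$h\subseteq\Col(\omega,\pi_0(\eta))$. If a true lift confirms $x\in A$, then
$x\in A$ by Theorem~\ref{thm:correct}.

\begin{definition}
A \emph{frame} for $x$ is a true lift $\pi$ which covers $x\oplus z$ and has
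$\crit(e_\pi)=\delta$. For such $\pi$, let $S_A(\pi,x)$ say that there are
\begin{enumerate}
\item an iteration map $t$ of $W_\pi$, given by a finite stack of countable trees
based on a proper initial segment of $j_\pi(W|\kappa)$, and
\item a lift $\pi_0$ which confirms $x\in A$ and is absorbed by $t$ through a
countable iteration.
\end{enumerate}
\end{definition}

Being a frame is $\Pi^1_{n+3}(z)$. By Fact~\ref{fact:K}(1), $S_A$ is
$\Sigma^1_{n+3}(z)$. This is one level below $A$, because $\pi_0$ is not required
to be true.

\begin{lemma}\label{lem:char}
$x\in A$ iff $S_A(\pi,x)$ holds for some frame $\pi$ for $x$.
\end{lemma}

\begin{proof}
Let $t$ and $\pi_0$ witness $S_A(\pi,x)$. By \eqref{eq:shift}, applied to $e_\pi$,
the model $\Ult(K,t)$ embeds into an iterate of $W_\pi$. So $\pi_0$ is true by
Lemma~\ref{lem:sound}, and $x\in A$.

Conversely, let $y$ witness $x\in A$. Choose $\lambda\in\Lambda$ above $\kappa$
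such that $x$, $y$ and $z$ have names in $V_\lambda$. Let $E$ be given by
Theorem~\ref{thm:absorb}, and choose $\lambda'\in\Lambda$ above $\lh(E)$. Then $E$
is a total extender on the sequence of $W_{\pi_{\lambda'}}$. In a further
collapse, $\pi_{\lambda'}$ is a frame for $x$, and $i_E$ and $\pi_\lambda$ witness
$S_A(\pi_{\lambda'},x)$. Now use (A1).
\end{proof}

\begin{lemma}\label{lem:compare}
Let $A$ and $B$ be $\Sigma^1_{n+4}$, and let $\pi$ and $\pi'$ be frames for $x$.
If $S_A(\pi,x)$ and $S_B(\pi',x)$, then $S_A(\pi',x)$ or $S_B(\pi,x)$.
\end{lemma}

\begin{proof}
Let $(t,\pi_0)$ and $(t',\pi'_0)$ be witnesses. The last models of $t$ and $t'$
are universal, so there are iteration maps $l$ and $l'$ from them to a common
weasel $Z$. Put $s=l\circ t$ and $s'=l'\circ t'$. By Fact~\ref{fact:K}(5),
$s\circ e_\pi$ and $s'\circ e_{\pi'}$ are the same map $e:K\to Z$. Both $e_\pi$
and $e_{\pi'}$ have critical point $\delta$. So for all
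$X\in P(\delta^{<\omega})\cap K$,
\[
 s(X)=e(X)\cap s(\delta)^{<\omega}
 \quad\text{and}\quad
 s'(X)=e(X)\cap s'(\delta)^{<\omega}.
\]
By symmetry assume $s(\delta)\le s'(\delta)$. We show $S_A(\pi',x)$.

For $b\in t(\delta)^{<\omega}$ we now have $b\in t(X)$ iff $l(b)\in s'(X)$. So
$[b,f]\mapsto[l(b),f]$ is an elementary embedding of $\Ult(K,t)$ into
$\Ult(K,s')$ which commutes with the ultrapower maps. Copy along it the iteration
which absorbs $\pi_0$. This shows that $\pi_0$ is absorbed by $s'$.

Only the restriction of $s'$ to $K|\delta^{+K}$ matters here. It is given by a
set sized part of the iteration, based on some $W_{\pi'}|\chi$. Consider the
statement
\begin{itemize}
\item[$\Psi(\chi)$:] there are an iteration map based on $W_{\pi'}|\chi$ and a
lift which is absorbed by it and confirms $x\in A$, all objects being countable.
\end{itemize}
It holds in a sufficiently large collapse $V[g][G]$. It is $\Sigma^1_{n+3}$ in
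$x$, $z$ and a code for $W_{\pi'}|\chi$. Let $h$ witness that $\pi'$ covers
$x\oplus z$. By Theorem~\ref{thm:correct}, $\Psi(\chi)$ holds in $M_{\pi'}[h][G]$.

So $M_{\pi'}[h]$ satisfies that some collapse forces $\Psi(\chi)$ for some $\chi$.
Now $W_0|\kappa\prec W_0$ gives $j_{\pi'}(W_0|\kappa)[h]\prec M_{\pi'}[h]$. Hence
$\chi$ and the collapse can be taken below $j_{\pi'}(\kappa)$. This ordinal is
countable, so $V[g]$ contains a generic for that collapse over $M_{\pi'}[h]$. By
correctness $\Psi(\chi)$ holds in $V[g]$, and this is $S_A(\pi',x)$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Let $A$ and $B$ be $\Sigma^1_{n+4}$ subsets of the plane, identified with sets of
reals, such that every pair of $\bS^1_{n+4}$ sets has the form $(A_p,B_p)$. Define
\begin{align*}
 A'&=\{x:\text{some frame $\pi$ for $x$ has }S_A(\pi,x)\wedge\neg S_B(\pi,x)\},\\
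 B'&=\{x:\text{some frame $\pi$ for $x$ has }S_B(\pi,x)\wedge\neg S_A(\pi,x)\}.
\end{align*}
These sets are $\Sigma^1_{n+4}(z)$. They are disjoint by Lemma~\ref{lem:compare}.
By Lemma~\ref{lem:char}, $A\setminus B\subseteq A'$ and
$B\setminus A\subseteq B'$.

Suppose that a $\bD^1_{n+4}$ set $D$ contains $A'$ and misses $B'$. Whenever $A_p$
and $B_p$ are complementary, $D_p=A_p$. So $D$ is universal for $\bD^1_{n+4}$, and
$\{p:(p,p)\notin D\}$ gives a contradiction. Thus separation fails in $V[g]$. By
(A1) and Lemma~\ref{lem:ambient} it fails in the original universe.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Steel's theorem quoted in the introduction, $M_1^\#(x)$ exists for all reals
$x$. Uniformization for $\bP^1_5$ gives reduction for $\bP^1_5$, and so separation
for $\bS^1_5$. By Theorem~\ref{thm:sep} with $n=1$, $M_2^\#(x)$ exists for all
reals $x$. This implies $\bP^1_3$-determinacy \cite{Ne,MSW}.
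\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
By \cite{Wo} every real has a sharp. If some $M_1^\#(r)$ does not exist, apply
Theorem~\ref{thm:sep} with $n=0$. Otherwise $\bD^1_2$-determinacy holds. Then
$\bS^1_4$ has the reduction property, and so it lacks the separation property
\cite{Mo}.
\end{proof}

\section{Open Questions}\label{sec:open}

Sections~\ref{sec:prelim} to~\ref{sec:abs} work for every $n$. The restriction
$n\le1$ enters in two places. One is the correctness theorem of
Section~\ref{sec:corr}. The other is Lemma~\ref{lem:sound}, where Shoenfield's
theorem makes $M'[G]$ correct for $\Sigma^1_2$ statements. For larger $n$ that
proof would need more correctness than the height of $M'$ provides.

\begin{question}
Does Lemma~\ref{lem:sound} hold for $n\ge2$?
\end{question}

The first open instance of Question~\ref{q:main} is now the following.

\begin{question}
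Do $(\triangle)$ and uniformization for $\bP^1_3$ and $\bP^1_5$ imply
$\bP^1_4$-determinacy?
\end{question}

Corollary~\ref{cor:four} says that at the fourth level $(\triangle)$ alone
excludes the pattern opposite to that of $\PD$.

\begin{question}
Does $(\triangle)$ refute $\bS^1_{2k}$-separation for every $k\ge1$?
\end{question}

\end{document}
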